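# The Approximability of Fully Dynamic Covering Linear Programs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study covering linear programs whose constraints are inserted and deleted over time. There are at most $n$ constraints, and each has at most $f$ nonzero coefficients. We give a deterministic algorithm that maintains a $(1+o(1))\ln f$-approximate solution in $f\cdot\mathrm{poly}(\log n,\log f)$ amortized update time, for arbitrary nonnegative coefficients. In this time, the best ratios previously known were about $\log n$ for general programs and about $\min(f,\log n)$ for fractional set cover.

We also determine the ratio achievable in polynomial update time, assuming the Strong Exponential Time Hypothesis (SETH). For every integer $k\ge1$, ratio $k+\epsilon$ is achievable in $\tilde O(fn^{1/k})$ time by known methods. We prove that ratio $k+1-\epsilon$ already requires $n^{1/k-o(1)}$ time, even for estimating the optimum with $f=n^{o(1)}$. So no constant ratio is possible in $\mathrm{poly}(f)\cdot n^{o(1)}$ time, although ratio $1+\epsilon$ is possible in $\tilde O(f)$ time when there are only insertions or only deletions.

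Our algorithm builds on the lazy global rebuilding that Bhattacharya, Henzinger and Nanongkai [FOCS'19] introduced for integral set cover. We apply it to the history of an online multiplicative-update algorithm.

## 1 Introduction

A *covering LP* has $m$ variables with positive costs $c_s$, and a collection $\mathcal E$ of *rows*. Each row $e$ is a nonzero vector $a_e\in\mathbb R^m_{\ge0}$. The program is

$$\mathrm{OPT}(\mathcal E)=\min\{c\cdot x:\ x\ge0,\ a_e\cdot x\ge1\text{ for all }e\in\mathcal E\}.$$

We say that $x$ *covers* $e$ if $a_e\cdot x\ge1$. When all coefficients are 0 or 1, we call the input a *set system*. The program is then fractional set cover. Its dual is fractional hypergraph matching, which maximizes $\sum_e y_e$ over $y\ge0$ subject to $\sum_e a_{es}y_e\le c_s$ for all $s$.

In the dynamic setting, $\mathcal E$ starts empty and changes through two operations.

**Insert**($a_e$): Add a row, given by its nonzero coefficients.

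**Delete**($e$): Remove the row $e$.

We are given upper bounds $n\ge2$ on the number of rows present at any time and $f$ on the number of nonzeros in a row. An algorithm has ratio $\alpha$ if, after each update, it stores a feasible $x$ of cost at most $\alpha\cdot\mathrm{OPT}$. All update times are amortized, and arithmetic operations take unit time. Reading an inserted row already takes $\Omega(f)$ time.

Let $U\geq 1$ be such that all nonzero ratios $a_{es}/c_s$ lie in $[1/U,U]$. The notation $\tilde O$ hides factors polynomial in $1/\epsilon$ and $\log(nfU)$.

**Perspective:** Covering LPs admit $(1+\epsilon)$-approximations in near-linear time [You14]. Bhattacharya, Kiss and Saranurak [BKS23] extended this to the partially dynamic setting, which includes insertions only and deletions only. They also showed that, under SETH, fully dynamic changes to individual matrix entries are intractable.

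Row updates are the standard model for dynamic set cover, and here the picture has been incomplete. The known upper bounds are of two kinds.

- For set systems, one can maintain an integral cover with ratio $(1+\epsilon)f$ [BHN19, BHNW21, BSZ25], or with ratio $O(\log n)$ [GKKP17, SU23]. Recent work adds worst-case guarantees [WC26] and exploits sparsity of the input [BS26].
- For general rows, the logarithmic method [BS80] applied to [BKS23] gives ratio $O(\log n)$.

The ratios $f$ and $\log n$ reflect integrality gaps and NP-hardness, and neither obstacle applies to an LP. Indeed, if we only count how much the solution moves, a $(1+\epsilon)$-approximation can be maintained with competitive recourse [BBLS23]. This leaves a basic question: *what ratio can a fully dynamic algorithm achieve for a covering LP with small update time?*

| Reference | Input | Updates | Ratio | Update time |
|---|---|---|---|---|
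| [BHN19, BHNW21, BSZ25] | set system | both | $(1+\epsilon)f$ | $\tilde O(f)$ |
| [GKKP17, SU23] | set system | both | $O(\log n)$ | $\tilde O(f)$ |
| [BKS23] | general | one kind | $1+\epsilon$ | $\tilde O(f)$ |
| [BS80] with [BKS23] | general | both | $O(\log n)$ | $\tilde O(f)$ |
| **Theorem 1.1** | general | both | $(1+o(1))\ln f$ | $\tilde O(f)$ |
| [BS80] with [BKS23] | general | both | $k+\epsilon$ | $\tilde O(fn^{1/k})$ |
| **Theorem 1.2** | set system | both | $k+1-\epsilon$ | at least $n^{1/k-o(1)}$ |

*Table 1: Dynamic covering LPs under row updates.*

**Theorem 1.1.** *For every $0<\epsilon\le1$, there is a deterministic fully dynamic algorithm for covering LPs with ratio $\alpha=(1+\epsilon)\ln f+O(\log(2/\epsilon))$ and amortized update time*
$$O\big(\epsilon^{-1}f\log n\cdot(\log n+\epsilon^{-1}\log(2f/\epsilon))\big).$$
*For set systems, it also maintains a feasible dual solution of value at least $\mathrm{OPT}/\alpha$.*

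Taking $\epsilon=1/\ln f$ for $f\ge3$ gives ratio $\ln f+O(\log\log f)$. This is an exponential improvement over $f$, and it is new even for set systems. Neither the ratio nor the update time depends on the magnitudes of the coefficients.

Our second theorem shows that the ratio cannot be made constant.

**Theorem 1.2.** *Assume SETH, and fix an integer $k\ge1$ and constants $\epsilon,\sigma>0$. No fully dynamic algorithm maintains a number $v$ with $\mathrm{OPT}\le v\le(k+1-\epsilon)\mathrm{OPT}$ in amortized time $n^{1/k-\sigma}\cdot\mathrm{poly}(m)$. This holds even for set systems with unit costs and $f\le m\le2^{O((\log\log n)^3)}$.*

The bound is matched by a combination of known tools, which we prove for completeness.

**Proposition 1.3.** *For every fixed integer $k\ge1$, ratio $k+\epsilon$ is achievable deterministically in $\tilde O(fn^{1/k})$ amortized time.*

So under SETH, for every fixed non-integer ratio $\alpha>1$, the optimal exponent of $n$ in the update time is exactly $1/\lfloor\alpha\rfloor$. The case $k=1$ of Theorem 1.2 is in the spirit of the lower bound in [BKS23]. We know of no earlier lower bound that rules out every constant ratio under row updates. We do not determine whether $\ln f$ is the best possible dependence on $f$ in Theorem 1.1.

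### 1.1 Technical Overview

**Previous Approaches:** The algorithm of [BHN19] raises the dual values of all uncovered elements together, which sorts the elements into levels. It pretends that deleted elements are still present, and it keeps one counter per level. When a counter runs out, it rebuilds that level and the levels constructed after it. The key observation is that if few elements are dead *by count* at every level, then little is dead *by weight* overall. The factor $f$ comes from buying every tight set.

Online algorithms avoid this factor by raising variables multiplicatively. They achieve ratio $O(\log f)$ under insertions [AAABN06, BN09], even for general coefficients [GN14]. However, one row may be responsible for most of the cost, and all later decisions depend on it. Deleting that row forces a restart.

**Our Approach and the Showcase (One Level):** We run an online update rule, but choose the order of its steps so that no small group of rows is responsible for much of the cost. Suppose that we have $n$ rows. We give each uncovered row the same small budget, and keep doubling the budget until at most $n/4$ rows remain uncovered.

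In the second-to-last round, more than $n/4$ rows spent their entire budget. No row spends more than four times that budget in total. Hence any $\gamma n$ rows account for an $O(\gamma)$ fraction of the spending. We can therefore keep this part of the solution for $\gamma n$ updates, regardless of which rows are deleted.

**The Fully-Dynamic Algorithm (Sketched).** The uncovered rows, together with newly inserted ones, go to the next level, which is half as large. That level *continues the same execution* of the online rule. So at all times our solution is the result of one valid online execution, and the factor $\ln f$ is paid only once across all the levels. To rebuild, we roll back a suffix of the execution. As in [BHN19], counters decide when this happens. Our levels are defined by numbers of rows rather than by weights, which removes the dependence on $U$.

**The Lower Bound (Sketched).** We build $k+1$ layers of rows. They have geometrically decreasing sizes and are replaced at geometrically increasing rates. Each layer confines the cheap solutions to a smaller group of variables, as in the classical lower bounds for online covering.

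The first $k$ layers test one SAT instance, each with a different split of its variables into a prefix and a suffix. We create a gap in each test using the distributed PCP framework of [ARW17], which was also used for dynamic lower bounds in [CP22]. A single satisfying assignment triggers all $k$ tests *at the same moment*. This yields $k+1$ disjoint rows.

## 2 Covering LPs in the Static Setting

By substituting $c_sx_s$ for $x_s$, we assume that all costs are 1. The cost of $x$ is then $\|x\|=\sum_sx_s$. Define $\mu_e=1/\max_sa_{es}$, which is the cost of covering $e$ alone. Thus $\mathrm{OPT}(\mathcal E)\ge\mu_e$ for all $e\in\mathcal E$. We fix the parameters

$$\delta=\epsilon/8,\qquad\Lambda=(1+\delta)\ln(1+f/\delta^2)+\delta,\qquad S=\lceil\log_{1+\delta}(1+f/\delta)\rceil.$$

We use the following variant of the online rule of [BN09, GN14]. A *step of size $\eta$ on row $e$* performs

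$$x_s\leftarrow x_s+\eta\,(a_{es}x_s+\delta/f)\qquad\text{for all }s\text{ with }a_{es}>0.$$

The step is *legal* if $0<\eta\le\delta\mu_e$ and $e$ is not covered just before the step. It is *full* if $\eta=\delta\mu_e$. A step takes $O(f)$ time.

Throughout this section, fix a sequence of legal steps starting from $x=0$. Let $y_e$ be the total size of the steps on row $e$, and write $y(F)=\sum_{e\in F}y_e$.

**Lemma 2.1.** *The final vector satisfies $\|x\|\le(1+\delta)\sum_ey_e$.*

*Proof.* A legal step increases $\|x\|$ by at most $\eta(a_e\cdot x+\delta)\le(1+\delta)\eta$. ∎

**Lemma 2.2.** *Fix a variable $s$ and a number $z>0$. Let $I$ consist of the steps that are on a row $e$ with $a_{es}>0$ and that begin with $x_s\le z/\delta$. Then*
$$\sum_{(e,\eta)\in I}\eta\cdot\min(1,a_{es}z)\le\Lambda z.$$

*Proof.* Define $\phi=x_s+\delta z/f$. For a step in $I$, let $t=\eta\min(1,a_{es}z)/z$. Then $t\le\eta a_{es}\le\delta$. The step increases $\phi$ by
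$$\frac\eta z\left(a_{es}z\cdot x_s+\frac{\delta z}f\right)\ge t\phi.$$
So it increases $\ln\phi$ by at least $\ln(1+t)\ge t/(1+\delta)$.

The quantity $\phi$ starts at $\delta z/f$ and never decreases. Just before the last step of $I$, it is at most $z/\delta+\delta z/f$. Hence the values of $t$ over all the other steps of $I$ sum to at most $(1+\delta)\ln(1+f/\delta^2)$. The last step adds at most $\delta$. ∎

The next lemma holds for an arbitrary collection of rows, whatever steps were taken on the other rows. We will apply it to the rows that have not been deleted.

**Lemma 2.3.** *Every collection $F$ of rows satisfies $y(F)\le\frac\Lambda{1-\delta}\mathrm{OPT}(F)$.*

*Proof.* Let $x^*$ be optimal for $F$. Consider a step on a row $e\in F$, and let $x$ be the vector just before it. Call a variable $s$ *small* if $x^*_s>0$ and $x_s\le x^*_s/\delta$.

Every other variable has $x^*_s\le\delta x_s$. Together, those variables contribute at most $\delta\,a_e\cdot x<\delta$ to $a_e\cdot x^*$. Since $a_e\cdot x^*\ge1$, we get
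$$\sum_{s\text{ small}}\min(1,a_{es}x^*_s)\ge1-\delta.$$
Multiply by the size of the step, and sum over all steps on rows of $F$. Applying Lemma 2.2 with $z=x^*_s$ to each $s$ with $x^*_s>0$ gives $(1-\delta)y(F)\le\Lambda\|x^*\|$. ∎

**Lemma 2.4.** *A row is covered once $S$ full steps have been performed on it.*

*Proof.* Pick $s$ with $a_{es}=1/\mu_e$. Each full step on $e$ multiplies $x_s+\delta\mu_e/f$ by $1+\delta$. After $S$ such steps, this quantity is at least $(1+f/\delta)\delta\mu_e/f=\mu_e+\delta\mu_e/f$. Hence $x_s\ge\mu_e$. ∎

## 3 Our Dynamic Algorithm

We use levels $0,\dots,L$, with the parameters
$$L=\lceil\log_2n\rceil,\qquad n_j=2^{L-j},\qquad\gamma=\delta/16.$$

### 3.1 Classification of rows

A row is *live* if it belongs to the current input $\mathcal E$. Every live row $e$ has a level $\ell(e)$, and $\mathcal E_{\ge j}$ denotes the live rows at level $j$ or higher.

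Each level $j$ owns a sequence $\Sigma_j$ of steps. Deleting a row does not undo its steps. A deleted row that still has a step in some $\Sigma_j$ is called *dead*. If a deleted row is inserted again, we treat it as a new row.

### 3.2 The invariants

For each level $j$, a counter $\mathcal C_j$ records the number of updates since that level was last built. The following invariants hold after each update has been processed.

**Invariant 3.1.** *The concatenation $\Sigma_0\Sigma_1\cdots\Sigma_L$ is a sequence of legal steps that leads from $0$ to the current solution $x$.*

**Invariant 3.2.** *Every live row $e$ is covered by the vector obtained after $\Sigma_0\cdots\Sigma_{\ell(e)}$.*

**Invariant 3.3.** *Every level $j$ has $\mathcal C_j\le\gamma n_j$.*

### 3.3 The Build subroutine

The subroutine Build($j,F$) receives a collection $F$ of at most $n_j$ live rows. It performs steps starting from the current vector $x$, records them as $\Sigma_j$, and returns a subcollection $F'\subseteq F$. We describe it in Section 5. The analysis uses only the following three properties.

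**Property 3.4.** *All steps are legal and are on rows of $F$. At the end, $|F'|\le\lfloor n_j/4\rfloor$ and every row of $F\setminus F'$ is covered.*

**Property 3.5.** *The call takes $O(fn_j(L+S))$ time.*

**Property 3.6.** *Let $Y_j$ be the total size of the steps in $\Sigma_j$. For every $D\subseteq F$ with $|D|\le\gamma n_j$, the steps of $\Sigma_j$ on rows of $D$ have total size at most*
$$\delta Y_j+\gamma2^{-j}\,\mathrm{OPT}(F\setminus D).$$

### 3.4 The dynamic algorithm

**Preprocessing phase:** We set $x=0$. All sequences are empty and all counters are zero. We regard each level as having been built with $F=\emptyset$.

**Handling an update:**

```
1. If e is inserted, make it live at level L.
   If e is deleted, remove it from its level.
2. Increase every counter by one.
3. Let j be the smallest level with C_j > γ n_j.
4. Let F be the live rows at levels ≥ j.
5. Undo the sequences Σ_L, ..., Σ_j, in this order.
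6. For i = j, ..., L:
7.     F' ← Build(i, F).
8.     Assign the rows of F \ F' to level i.
9.     F ← F' and C_i ← 0.
```

The level in line 3 exists because $\gamma n_L<1$. We refer to lines 4–9 as Rebuild($\ge j$).

**Data structures:** We keep the live rows of each level in a doubly linked list. With each step we store the values it overwrote, so undoing a step costs no more than performing it. We also maintain $\|x\|$ and the totals $y_e$ over the sequence in Invariant 3.1.

**Correctness of the invariants:** We first check that each call to Build($i,F$) has $|F|\le n_i$. For $i>j$, this follows from Property 3.4. For $i=j=0$, it follows from $n\le n_0$.

Now let $i=j\ge1$. When level $j-1$ was last built, it passed on at most $n_{j-1}/4$ rows. Since then, $\mathcal E_{\ge j}$ has gained rows only through insertions. The minimality of $j$ gives $\mathcal C_{j-1}\le\gamma n_{j-1}$, counting the current update. Hence
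$$|\mathcal E_{\ge j}|\le(1/4+\gamma)n_{j-1}\le n_j.$$

Since $\lfloor n_L/4\rfloor=0$, the last call returns no rows. So every row collected in line 4 receives a level at which it is covered. The sequences below level $j$ are untouched, and Invariant 3.2 follows. Invariant 3.1 holds because we remove a suffix of a legal sequence and then append legal steps. Invariant 3.3 follows from the choice of $j$.

Steps never decrease a variable, so Invariant 3.2 implies that $x$ is feasible.

## 4 Analysis of our dynamic algorithm

### 4.1 Bounding the update time

**Theorem 4.1.** *The amortized update time is $O(fL(L+S)/\gamma)$.*

*Proof.* Lines 1–3 take $O(f+L)$ time. We charge the undoing of a step to the call that performed it. By Property 3.5, and since the $n_i$ decrease geometrically, Rebuild($\ge j$) takes $O(fn_j(L+S))$ time.

Distribute this time evenly among the more than $\gamma n_j$ updates counted by $\mathcal C_j$. Each receives a charge of $O(f(L+S)/\gamma)$. The counter is then reset, so an update is charged at most once by each of the $L+1$ levels. ∎

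Since $S=O(\epsilon^{-1}\log(2f/\epsilon))$, this is the time bound in Theorem 1.1.

### 4.2 Bounding the approximation ratio

Let $Y=\sum_jY_j$ be the total size of all recorded steps. Write $Y=y(\mathcal E)+Y_{dead}$, where $Y_{dead}$ is the total size of the steps on dead rows. Let $\mathrm{OPT}=\mathrm{OPT}(\mathcal E)$.

**Lemma 4.2.** *We always have $Y_{dead}\le\delta Y+\delta\,\mathrm{OPT}$.*

*Proof.* Fix a level $j$. Let $F$ be the input to its most recent Build, and let $D$ consist of the rows of $F$ deleted since then. Invariant 3.3 gives $|D|\le\gamma n_j$. All rows of $F\setminus D$ are live, so $\mathrm{OPT}(F\setminus D)\le\mathrm{OPT}$.

By Property 3.6, level $j$ contributes at most $\delta Y_j+\gamma2^{-j}\mathrm{OPT}$ to $Y_{dead}$. Sum over $j$ and use $2\gamma\le\delta$. ∎

*Proof of Theorem 1.1.* Lemma 4.2 gives
$$(1-\delta)Y\le y(\mathcal E)+\delta\,\mathrm{OPT}.\tag{4.1}$$
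Invariant 3.1 lets us apply Lemmas 2.1 and 2.3, so
$$\|x\|\le(1+\delta)Y\le\frac{1+\delta}{1-\delta}\left(\frac\Lambda{1-\delta}+\delta\right)\mathrm{OPT}.$$
We have $\ln(1+f/\delta^2)\le\ln f+\ln(1+1/\delta^2)$ and $(1+\delta)^2/(1-\delta)^2\le1+8\delta=1+\epsilon$. This gives the claimed ratio.

It remains to construct the dual solution for a set system. After our normalization, every nonzero coefficient of the variable $s$ equals $1/c_s$. Any legal step on a row that contains $s$ therefore begins with $x_s<c_s$. Lemma 2.2 with $z=c_s$ shows that the values $y_e$ of the rows containing $s$ sum to at most $\Lambda c_s$. So $(y_e/\Lambda)_{e\in\mathcal E}$ is feasible for the original dual.

Finally, $\mathrm{OPT}\le\|x\|\le(1+\delta)Y$, and (4.1) gives $y(\mathcal E)\ge(1-3\delta)\mathrm{OPT}$. The dual solution thus has value at least $(1-3\delta)\mathrm{OPT}/\Lambda$. Since $(1+\delta)/(1-3\delta)\le1+\epsilon$, this is at least $\mathrm{OPT}/\alpha$. ∎

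## 5 Describing the Build($j,F$) subroutine

Let $r=\lfloor n_j/4\rfloor$. The subroutine has three parts.

**Part 1:** If $|F|\le r$, return $F$ without performing any step.

**Part 2:** Let $\mu$ be the $(r+1)$-th largest value of $\mu_e$ over $e\in F$. Set $\theta\leftarrow\mu/2^L$ and $F'\leftarrow F$.

**Part 3:** Perform the following *round*. Visit the rows $e\in F'$ one at a time, giving each a budget of $\theta$.

- While $e$ is uncovered and its remaining budget $b$ is positive, perform a step of size $\min(b,\delta\mu_e)$ on $e$, and subtract that size from $b$.
- If $e$ is covered at the end of its visit, remove it from $F'$.

If $|F'|\le r$ after the round, return $F'$. Otherwise, double $\theta$ and repeat Part 3.

### 5.1 Justifying Properties 3.4, 3.5 and 3.6

*Proof of Property 3.4.* The steps are legal by construction, and a covered row remains covered during the call. The size bound is the stopping condition. Termination is shown in the next proof. ∎

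*Proof of Property 3.5.* Part 2 takes $O(fn_j)$ time using linear-time selection. By Lemma 2.4, a round with $\theta\ge S\delta\mu$ removes every remaining row with $\mu_e\le\mu$. At most $r$ rows have $\mu_e>\mu$. So there are $O(L+\log S)$ rounds.

A row receives at most $S$ full steps during the call, and at most one other step per round. Each step and each coverage test takes $O(f)$ time. ∎

*Proof of Property 3.6.* There is nothing to prove if the call returns in Part 1. We consider two other cases.

*Case (1): There is exactly one round.* The steps on rows of $D$ have total size at most $\gamma n_j\mu/2^L=\gamma2^{-j}\mu$. At least $r+1$ rows of $F$ have $\mu_e\ge\mu$, whereas $|D|\le r$ because $\gamma\le1/4$. One of these rows lies in $F\setminus D$, so $\mu\le\mathrm{OPT}(F\setminus D)$.

*Case (2): There are at least two rounds.* Let $\theta$ be the budget in the last round. The preceding round left at least $r+1>n_j/4$ rows in $F'$, and each of them spent its whole budget $\theta/2$. Hence $Y_j>n_j\theta/8$.

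Every row spends less than $2\theta$ over all the rounds. So the rows of $D$ spend at most $2\gamma n_j\theta\le16\gamma Y_j=\delta Y_j$. ∎

## 6 The tradeoff between ratio and update time

### 6.1 The lower bound

We use SETH in the following form, which is equivalent to the usual one by the sparsification lemma [IPZ01].

> For every $\tau>0$ there is a constant $c$ such that satisfiability of CNF formulas with $N$ variables and at most $cN$ clauses cannot be decided in $O(2^{(1-\tau)N})$ time.

Suppose that the algorithm excluded by Theorem 1.2 exists. We may assume $\epsilon<1$ and $\sigma<1/k$. Set $\xi=\epsilon/(2(k+1))$.

Fix any constant $c$, and take a formula with $N$ variables and at most $cN$ clauses. After padding, split its variables into $k+1$ equal blocks. Each block has $\rho=2^{N/(k+1)}$ assignments. For $j\in\{1,\dots,k\}$, a *$j$-prefix* is an assignment to blocks $1,\dots,j$, and a *$j$-suffix* is an assignment to the remaining blocks.

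**The test.** We use the protocol of Aaronson and Wigderson [AW09], as in [ARW17]. Let $T=\lceil\log^2N\rceil$ and $H=\lceil cN/T\rceil$. Index the clauses by pairs $(t,h)\in[T]\times[H]$. Treat any unused index as a clause that every partial assignment satisfies. Choose a prime $Q=O(N)$ with $Q>T$ and $Q\ge2H/\xi$.

For a partial assignment $\pi$ and $t\in[T]$, define $p_{\pi,t}$ to be the polynomial over $\mathbb F_Q$ of degree less than $H$ with the following values on $[H]$. Its value at $h$ is $0$ if $\pi$ makes some literal of clause $(t,h)$ true, and is $1$ otherwise.

A *proof* is a polynomial over $\mathbb F_Q$ of degree at most $2H-2$ that vanishes on $[H]$. There are at most $Q^H=2^{o(N)}$ proofs.

Let $\Gamma=\mathbb F_Q^T\cup\{\bot\}$. The *message* of a prefix $\pi$ at a point $r\in\mathbb F_Q$ is
$$q(\pi,r)=(p_{\pi,t}(r))_{t\in[T]}\in\Gamma.$$
Given a suffix $\beta$ and a proof $\Phi$, we say that $(\beta,\Phi)$ *accepts* $z\in\Gamma$ at $r$ if
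$$z\ne\bot\quad\text{and}\quad\sum_tz_t\,p_{\beta,t}(r)=\Phi(r).$$
Otherwise it *rejects* $z$ at $r$.

**Claim 6.1.** *Let $\pi$ be a $j$-prefix and let $\beta$ be a $j$-suffix.*

1. *If $\pi\beta$ satisfies the formula, then for some proof $\Phi$, the pair $(\beta,\Phi)$ accepts $q(\pi,r)$ at every $r$.*
2. *Otherwise, for every proof $\Phi$, the pair $(\beta,\Phi)$ rejects $q(\pi,r)$ at no fewer than $(1-\xi)Q$ points $r$.*

*Proof.* Let $\Psi=\sum_tp_{\pi,t}\,p_{\beta,t}$. For $h\in[H]$, the value $\Psi(h)$ counts the clauses $(t,h)$ that $\pi\beta$ fails to satisfy. This count is at most $T<Q$. So $\Psi$ is a proof exactly when $\pi\beta$ is satisfying.

Moreover, $q(\pi,r)$ is accepted at $r$ exactly when $\Psi(r)=\Phi(r)$. In case 1, take $\Phi=\Psi$. In case 2, the polynomials $\Psi$ and $\Phi$ are distinct, so they agree on at most $2H\le\xi Q$ points. ∎

**The set system.** There is one unit-cost variable for each tuple $(r,z_1,\dots,z_k)\in\mathbb F_Q\times\Gamma^k$. Thus $m=2^{O(\log^3N)}$. We identify a row with its support.

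Fix proofs $\Phi_1,\dots,\Phi_k$ and a $k$-prefix $\pi$. Let $\pi_j$ be the restriction of $\pi$ to the first $j$ blocks. The instance has $k+1$ layers.

- For $j\le k$, layer $j$ has one row for each $j$-suffix $\beta$:
$$R_j(\beta)=\{(r,z):\ z_i=q(\pi_i,r)\text{ for all }i<j,\text{ and }(\beta,\Phi_j)\text{ rejects }z_j\text{ at }r\}.$$
- Layer $k+1$ has the single row
$$R_{k+1}=\{(r,z):\ z_i=q(\pi_i,r)\text{ for all }i\le k\}.$$

Every row is nonempty, because $\bot$ is always rejected. Layer $j$ has $\rho^{k+1-j}$ rows, so we may take $n=2\rho^k$. Then $N=\Theta(\log n)$ and $m=2^{O((\log\log n)^3)}$.

**Lemma 6.2.** *If the formula is unsatisfiable, then $\mathrm{OPT}\le1/(1-\xi)$ for every choice of $\Phi_1,\dots,\Phi_k$ and $\pi$.*

*Proof.* The row $R_{k+1}$ has exactly one variable for each $r$. Give each of these $Q$ variables the value $1/((1-\xi)Q)$, and set all other variables to zero. By Claim 6.1(2), every row $R_j(\beta)$ contains at least $(1-\xi)Q$ of them. So all the rows are covered. ∎

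**Lemma 6.3.** *If the formula is satisfiable, then $\mathrm{OPT}\ge k+1$ for some choice of $\Phi_1,\dots,\Phi_k$ and $\pi$.*

*Proof.* Fix a satisfying assignment. Let $\pi$ be its $k$-prefix and let $\beta_j$ be its $j$-suffix. Choose $\Phi_j$ by applying Claim 6.1(1) to $\pi_j$ and $\beta_j$.

Every variable $(r,z)$ in $R_j(\beta_j)$ has $z_j\ne q(\pi_j,r)$. Every variable in a row of a later layer has $z_j=q(\pi_j,r)$. Hence the rows $R_1(\beta_1),\dots,R_k(\beta_k),R_{k+1}$ are pairwise disjoint. Each requires total value at least 1. ∎

*Proof of Theorem 1.2.* For each tuple of proofs, enumerate the $k$-prefixes $\pi$ in lexicographic order, with block 1 changing most slowly. Layer $j$ depends on $\pi$ only through its first $j-1$ blocks. Whenever those blocks change, delete the rows of layer $j$ and then insert the new ones. Once all the layers correspond to the current $\pi$, read the estimate $v$.

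If the formula is unsatisfiable, Lemma 6.2 shows that every estimate satisfies
$$v\le\frac{k+1-\epsilon}{1-\xi}<k+1.$$
If it is satisfiable, Lemma 6.3 shows that some estimate is at least $k+1$. So the estimates decide satisfiability.

For one tuple of proofs, layer $j$ has $\rho^{j-1}$ versions, each with $\rho^{k+1-j}$ rows. This gives $O(k\rho^k)$ updates in total. There are $2^{o(N)}$ tuples of proofs, and each row can be written down in $2^{o(N)}$ time. The total running time is therefore
$$2^{o(N)}\cdot\rho^k\cdot n^{1/k-\sigma}=2^{o(N)}\rho^{k+1-k\sigma}=2^{(1-k\sigma/(k+1))N+o(N)}.$$
The saving in the exponent does not depend on $c$, which contradicts SETH. ∎

The update sequence depends only on the formula. Under randomized SETH, the theorem therefore also applies to bounded-error algorithms against an oblivious adversary: run $O(N)$ independent copies and take the median of their estimates.

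### 6.2 The matching upper bound

*Proof of Proposition 1.3.* We apply the method of [BS80]. Let $\rho=\lceil n^{1/k}\rceil$, and partition the rows into buckets $1,\dots,k$. Each bucket runs the deletion-only algorithm of Lemma A.1 with accuracy $\epsilon/k$. We output the sum of the $k$ solutions. This sum is feasible, and its cost is at most $(k+\epsilon)\mathrm{OPT}$.

A deletion is passed to the bucket that holds the row. On an insertion, find the smallest $i$ such that buckets $1,\dots,i$ and the new row together contain at most $\rho^i$ rows. Put all these rows in bucket $i$, and restart that bucket. Including its future deletions, this costs $\tilde O(f\rho^i)$.

If $i=1$, charge this cost to the insertion. If $i>1$, the minimality of $i$ implies that more than $\rho^{i-1}$ rows have just entered bucket $i$. Charge $\tilde O(f\rho)$ to each of them. Rows only move to higher buckets, so each row is charged at most $k$ times. ∎

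## References

- **[AAABN06]** N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder, J. Naor. A general approach to online network optimization problems. *ACM Trans. Algorithms*, 2006.
- **[ARW17]** A. Abboud, A. Rubinstein, R. Williams. Distributed PCP theorems for hardness of approximation in P. FOCS 2017.
- **[AW09]** S. Aaronson, A. Wigderson. Algebrization: a new barrier in complexity theory. *ACM Trans. Comput. Theory*, 2009.
- **[BBLS23]** S. Bhattacharya, N. Buchbinder, R. Levin, T. Saranurak. Chasing positive bodies. FOCS 2023.
- **[BHN19]** S. Bhattacharya, M. Henzinger, D. Nanongkai. A new deterministic algorithm for dynamic set cover. FOCS 2019.
- **[BHNW21]** S. Bhattacharya, M. Henzinger, D. Nanongkai, X. Wu. Dynamic set cover: improved amortized and worst-case update time. SODA 2021.
- **[BKS23]** S. Bhattacharya, P. Kiss, T. Saranurak. Dynamic algorithms for packing-covering LPs via multiplicative weight updates. SODA 2023.
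- **[BN09]** N. Buchbinder, J. Naor. Online primal-dual algorithms for covering and packing. *Math. Oper. Res.*, 2009.
- **[BS80]** J. Bentley, J. Saxe. Decomposable searching problems I: static-to-dynamic transformation. *J. Algorithms*, 1980.
- **[BS26]** A. Bukov, S. Solomon. Dynamic dominating set in uniformly sparse graphs. arXiv:2607.24514, 2026.
- **[BSZ25]** A. Bukov, S. Solomon, T. Zhang. Nearly optimal dynamic set cover: breaking the quadratic-in-$f$ time barrier. SODA 2025.
- **[CP22]** X. Chen, B. Peng. On the complexity of dynamic submodular maximization. STOC 2022.
- **[GKKP17]** A. Gupta, R. Krishnaswamy, A. Kumar, D. Panigrahi. Online and dynamic algorithms for set cover. STOC 2017.
- **[GN14]** A. Gupta, V. Nagarajan. Approximating sparse covering integer programs online. *Math. Oper. Res.*, 2014.
- **[IPZ01]** R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.*, 2001.
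- **[SU23]** S. Solomon, A. Uzrad. Dynamic $((1+\epsilon)\ln n)$-approximation algorithms for minimum set cover and dominating set. STOC 2023.
- **[WC26]** Fully dynamic weighted set cover: worst-case recourse and update time. arXiv:2612.12993, 2026.
- **[You14]** N. Young. Nearly linear-work algorithms for mixed packing/covering and facility-location linear programs. arXiv:1407.3015, 2014.

## Appendix A: A Deletion-Only Algorithm for Covering LPs

The following result is due to [BKS23]. We include a proof by greedy multiplicative weights, in the form needed for Proposition 1.3. As before, all costs are 1.

**Lemma A.1.** *Given a covering LP with $n'\le n$ rows, one can deterministically maintain a $(1+\epsilon)$-approximate solution under row deletions in $\tilde O(fn')$ total time.*

*Proof.* Let $\zeta$ be a sufficiently small constant multiple of $\epsilon$, and set $B=\zeta^{-1}\ln(2n)$. While any row remains, $\mathrm{OPT}\in[1/U,nU]$. We run one process for each guess $\lambda=(1+\zeta)^i/U$, $i\ge 0$, up to the first guess that is at least $nU$.

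**The process.** Start with $x=0$. A row is *open* if it has not been deleted and $a_e\cdot x<B$. Give each open row the weight and rounded weight
$$p_e=\exp(-a_e\cdot x),\qquad\hat p_e=\exp\big(-\zeta\lfloor a_e\cdot x/\zeta\rfloor\big)\in[p_e,e^\zeta p_e].$$
Let $P$ and $\hat P$ be their respective sums. All sums and maxima below range over open rows.

Call a variable $s$ *cheap* if $\sum_e\hat p_ea_{es}\ge\hat P/\lambda$. While there is an open row and a cheap variable $s$, increase $x_s$ by $\Delta=\zeta/\max_ea_{es}$. Resume this loop after each deletion. The process is *finished* once no row is open.

**Correctness.** Suppose that the loop has stopped and the process is unfinished. For an optimal $x^*$, we have
$$\hat P\le\sum_e\hat p_e\,a_e\cdot x^*<\hat P\cdot\mathrm{OPT}/\lambda.$$
So $\mathrm{OPT}>\lambda$.

Next, each increment decreases $P$ by at least
$$(1-\zeta)\Delta\sum_ep_ea_{es}\ge(1-2\zeta)\Delta P/\lambda,$$
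and closing a row only decreases $P$. Thus $P\le n\exp(-(1-2\zeta)\|x\|/\lambda)$ at all times.

Just before the last increment, $P>e^{-B}$. That increment is at most $\zeta\lambda$, because a cheap variable has $\max_ea_{es}\ge1/\lambda$. Hence
$$\|x\|\le\frac{\lambda(B+\ln n)}{1-2\zeta}+\zeta\lambda.$$
For a finished process, $x/B$ is therefore feasible and has cost at most $(1+O(\zeta))\lambda$.

We output this vector for the smallest finished guess, or $0$ if no rows remain. The largest guess is always finished. The smallest finished guess is at most $(1+\zeta)\mathrm{OPT}$, since it is either $1/U$ or follows an unfinished guess.

**Running time.** After $\lceil2B/\zeta\rceil$ increments of $x_s$, every row whose coefficient was within a factor 2 of $\max_ea_{es}$ is closed. So each variable is incremented $O(B\zeta^{-1}\log(2U))$ times, at the cost of one scan of its column each time.

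Each $\hat p_e$ changes $O(B/\zeta)$ times. Each change updates at most $f$ of the sums $\sum_e\hat p_ea_{es}$, which we keep in a heap. Thus one process takes $\tilde O(fn')$ total time. There are $\tilde O(1)$ processes, and the output switches to each of them at most once. ∎
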